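\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}

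\begin{document}

\title{Affine cones over smooth divisors\\ of degree at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth divisor of degree at least three in an arbitrary smooth projective variety contains no cylinder that is polar with respect to an ample divisor of the ambient variety. The same holds for products of such divisors, and in every characteristic. In characteristic zero, the corresponding affine cones have no non-trivial $\Ga$-actions.

\medskip
\noindent\textbf{Keywords.} affine cone, ample divisor, cylinder, equivariant Chow group, formal loop, $\Ga$-action.
\end{abstract}

The ground field $\Bbbk$ is algebraically closed. Its characteristic is arbitrary unless we say otherwise.

\section{Introduction}

In 2003, H.~Flenner and M.~Zaidenberg asked whether the additive group can act non-trivially on the Fermat cubic cone in $\Aff^4$ (\cite[Question~2.22]{FZ}). One may ask the same about the \emph{generalized cone}
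$$
\operatorname{Spec}\bigoplus_{l\geqslant0}H^0\big(X,\cO_X(lH)\big)
$$
over any smooth projective variety $X$ with an ample divisor $H$. T.~Kishimoto, Yu.~Prokhorov and M.~Zaidenberg translated this into a question about $X$ itself.

\begin{definition}[\cite{KPZ1}]
A \emph{cylinder} in $X$ is an open subset isomorphic to $Z\times\Aff^1$, where $Z$ is an affine variety. It is \emph{$H$-polar} if its complement is the support of an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}H$.
\end{definition}

\begin{lemma}\label{lemma:KPZ}
In characteristic $0$, the group $\Ga$ acts non-trivially on the generalized cone over $(X,H)$ exactly when $X$ has an $H$-polar cylinder.
\end{lemma}
\begin{proof}
See \cite[Corollary~3.2]{KPZ2}.
\end{proof}

I.~Cheltsov, J.~Park and J.~Won answered the original question by proving

\begin{theorem}\label{theorem:CPW}
In characteristic $0$, no smooth cubic surface has an anticanonical polar cylinder.
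\end{theorem}
\begin{proof}
See \cite[Theorem~1.7]{CPW1}.
\end{proof}

Later work has treated singular del Pezzo surfaces (\cite{CPW2}), other polarisations (\cite{CPW3}, \cite{JKP}), Pham--Brieskorn threefolds (\cite{CD}) and surfaces in positive characteristic (\cite{LNS}). In higher dimensions, the obstructions described in the surveys \cite{CPPZ} and \cite{DKKW} come from irrationality or from log canonical thresholds. They do not apply to a rational Fano variety whose $\alpha$-invariant is less than $1$.

We show that Theorem~\ref{theorem:CPW} depends neither on the dimension nor on the ambient space $\PP^3$, but only on the degree. The degree has a meaning in any ambient variety.

\begin{definition}
Let $D$ be an ample Cartier divisor on a projective variety $Y$. Its \emph{degree} $\ell(D)$ is the minimum of $D\cdot\beta$ over the non-zero classes $\beta\in\overline{\mathrm{NE}}(Y)$ that have integral intersection with every Cartier divisor.
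\end{definition}

For a hypersurface in a projective space or in a Grassmannian, this is the degree of its equation. By Kleiman's criterion, every sum of three ample Cartier divisors has degree at least $3$. Our main result is

\begin{theorem}\label{theorem:main}
Let $Y$ be a smooth projective variety and let $X\subset Y$ be a smooth ample divisor with $\ell(X)\geqslant3$. Then $X$ has no $H|_X$-polar cylinder for any ample divisor $H$ on $Y$.
\end{theorem}

The case of a cubic in $Y=\PP^3$ is Theorem~\ref{theorem:CPW}, which we do not use. Since nothing is assumed about $Y$ and $H$, the cones below need not be complete intersections, or even $\mathbb Q$-Gorenstein.

\begin{corollary}
In characteristic $0$, the generalized cone over a pair $(X,H|_X)$ as in Theorem~\ref{theorem:main} has no non-trivial $\Ga$-action.
\end{corollary}

Often this covers all the polarisations of $X$.

\begin{corollary}\label{corollary:all}
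In characteristic $0$, let $Y=Y_1\times\cdots\times Y_l$, where each $Y_i$ is a smooth Fano variety of Picard rank one and dimension at least $2$, for instance a Grassmannian of dimension at least $2$. Suppose that $\dim Y\geqslant4$. Let $X\subset Y$ be a smooth divisor of multidegree $(d_1,\ldots,d_l)$ with all $d_i\geqslant3$. Then no generalized cone over $X$ has a non-trivial $\Ga$-action. If $l=1$, then $X$ has no cylinder at all.
\end{corollary}
\begin{proof}
The divisor $X$ is linearly equivalent to a sum of three ample divisors, and $\Pic Y\cong\Pic X$ by the Lefschetz theorem (\cite[Example~3.1.25]{La}). For each $i$, it contains a curve in a slice $Y_i\times\{\mathrm{point}\}$. Hence every ample divisor on $X$ is the restriction of an ample divisor on $Y$. If $l=1$, every non-zero effective divisor on $X$ is ample, so that every cylinder is polar.
\end{proof}

In fact we prove a wider statement, in which several divisors share the ampleness. Theorem~\ref{theorem:main} is the case $k=m=1$.

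\begin{theorem}\label{theorem:technical}
Let $X_1,\ldots,X_k$ be effective divisors on a smooth projective variety $Y$ whose scheme-theoretic intersection $X$ is smooth of codimension $k$. Suppose that for some $m\leqslant k$
\begin{itemize}
\item the divisor $X_1+\cdots+X_m$ is ample;
\item for each $i\leqslant m$ we have $X_i\sim f_i^*D_i$, where $f_i\colon Y\to Y_i$ is a morphism to a projective variety and $D_i$ is an ample Cartier divisor on $Y_i$ with $\ell(D_i)\geqslant3$.
\end{itemize}
Then $X$ has no $H|_X$-polar cylinder for any ample divisor $H$ on $Y$.
\end{theorem}

The hypotheses are preserved by products. Taking $Y=(\PP^3)^m$, we obtain

\begin{corollary}
No product of smooth cubic surfaces has an anticanonical polar cylinder.
\end{corollary}

These products are rational, they contain cylinders, and their $\alpha$-invariants are less than~$1$.

\begin{remark}
The bound $3$ in Theorem~\ref{theorem:main} is optimal, since a quadric contains an affine space as the complement of a tangent hyperplane section. The divisor $X$ must be smooth, since singular du Val cubic surfaces have anticanonical polar cylinders (\cite{CPW2}). The polarisation must come from $Y$, since a smooth cubic surface has a polar cylinder for every ample class not proportional to the anticanonical one (\cite{CPW3}).

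Two questions remain open here. We do not know whether it is enough to require $X\cdot C\geqslant3$ for the rational curves $C\subset Y$. We also do not know whether $X$ can have cylinders other than those excluded above when $\dim X\geqslant3$.
\end{remark}

Let us describe the proof. The cone over $X$ is given by an equation $F=0$ in the cone over $Y$. We consider formal loops $\gamma(u)$ in the latter, with $\Gm$ rotating the variable $u$. If $\gamma$ has a pole, then $F(\gamma)$ has room for a pole of order at least three. The coefficients of $u^{-1}$ and $u^{-2}$ in $F(\gamma)$ can therefore be changed freely. From this we deduce that the cycle of loops without poles is not rationally equivalent, modulo $2$, to an invariant cycle disjoint from it. A polar cylinder would give such an equivalence, by translating the loops by $au^{-1}$ along its fibers and letting $a$ tend to infinity.

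The use of algebraic loop spaces with their rotation goes back to A.~Givental (\cite{Gi}). Our conditions on $F(\gamma)$ are modelled on the contact loci of J.~Denef and F.~Loeser (\cite{DL}). The role of lattices in the tangent spaces of a loop space is explained by V.~Drinfeld in \cite{Dr}. We borrow these ideas, but no results, from the three papers.

Section~\ref{sec:prelim} contains the arguments with Chow groups. In Section~\ref{sec:loops}, we construct a finite-dimensional substitute for the loop space and apply these arguments to it. Theorem~\ref{theorem:technical} is proved in Section~\ref{sec:cylinders}. The fact that our substitute is a scheme (Lemma~\ref{lemma:closed}) is what allows $Y$ to be arbitrary, and its proof is postponed to Section~\ref{sec:closed}.

\section{Preliminaries}\label{sec:prelim}

Put $T=\Gm$. By a \emph{$T$-scheme} we mean an invariant locally closed subset of the projectivization of a representation of $T$. All such subsets carry the reduced structure. The letter $r$ always denotes a power of $2$. For a $T$-scheme $\cZ$, we write $\cZ^r$ for the fixed locus of the group scheme $\mu_r$. The group $T_r=T/\mu_r\cong\Gm$ acts on it.

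We denote by $\Ch(\cZ)$ and $\Ch^T(\cZ)$ the ordinary and the equivariant Chow groups modulo $2$. In each degree, the latter is a Chow group of $\cZ_T=(\cZ\times(\Aff^q\setminus0))/T$ with $q\gg0$ (\cite{EG}). It is a module over $\mathbb F_2[z]$ generated by the classes of invariant subvarieties. A rational function $f$ of weight $l$ on such a subvariety $\Gamma$ satisfies
\begin{equation}\label{eq:div}
[\operatorname{div}f]=lz[\Gamma]
\end{equation}
(\cite[Theorem~2.1]{Br}). The multiples of $z$ map to zero in $\Ch(\cZ)$. We use the same letter $z$ for the groups $T_r$. Restriction along $T_r\to T_{2r}$, followed by push-forward, gives a map
$$
\iota\colon\Ch^{T_{2r}}(\cZ^{2r})\longrightarrow\Ch^{T_r}(\cZ^r)
$$
which sends $[\Gamma]$ to $[\Gamma]$. The following is a standard form of localization.

\begin{lemma}\label{lemma:localization}
For every $\eta\in\Ch^{T_r}(\cZ^r)$, some multiple $z^l\eta$ lies in the $\mathbb F_2[z]$-span of the image of $\iota$.
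\end{lemma}
\begin{proof}
Let $\Gamma\subset\cZ^r$ be an invariant subvariety not contained in $\cZ^{2r}$. Some ratio of homogeneous coordinates is a non-zero function $f$ of odd $T_r$-weight on $\Gamma$. Then $z[\Gamma]=[\operatorname{div}f]$, and we use induction on $\dim\Gamma$.
\end{proof}

We call a morphism $\cZ\to\Aff^l$ \emph{piecewise trivial} if $\cZ$ has a finite filtration by closed subsets whose successive differences are isomorphic over $\Aff^l$ to products $S\times\Aff^l$. No equivariance is required. For a regular function $\epsilon$ of some weight, we write $\epsilon^!$ for intersection with the pseudo-divisor $\{\epsilon=0\}$ (\cite[\S2.3]{Fu}).

\begin{lemma}\label{lemma:splitting}
Let $\epsilon$ be a regular function of even weight on a $T$-scheme $\cZ$, with zero set $\cZ_0$. Let $\cZ_1\subset\cZ_0$ be a closed invariant subset such that $\epsilon$ is piecewise trivial on $\cZ\setminus\cZ_1$. Then
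\begin{enumerate}
\item the map $\epsilon^!\colon\Ch^T(\cZ\setminus\cZ_1)\to\Ch^T(\cZ_0\setminus\cZ_1)$ is bijective;
\item the group $\Ch^T(\cZ_1)$ injects into $\Ch^T(\cZ_0)$, and $\Ch^T(\cZ_0)=\Ch^T(\cZ_1)\oplus\epsilon^!\Ch^T(\cZ)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cC(\cZ)=\bigoplus_{x\in\cZ_T}K^M_*(\Bbbk(x))/2$ be the cycle complex of M.~Rost (\cite{Ro}). The Chow groups modulo $2$ form the part of its homology with coefficients in $K_0^M/2$. A closed subset gives a subcomplex, and the quotient is the complex of the complement.

On $\cZ_T$, the function $\epsilon$ is a section of the square of a line bundle. Its symbol $\{\epsilon\}\in K_1^M/2$ is therefore defined wherever $\epsilon\ne0$. We obtain a map of complexes
$$
\cC(\cZ)\longrightarrow\cC(\cZ\setminus\cZ_0)\xrightarrow{\ \{\epsilon\}\ }\cC(\cZ\setminus\cZ_0)\xrightarrow{\ \partial\ }\cC(\cZ_0),
$$
compatible with closed subsets and their complements. It sends a subvariety to the divisor of $\epsilon$ on it, or to zero if $\epsilon$ vanishes on it. As the weight is even, it induces $\epsilon^!$.

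For the coordinate $\epsilon$ on $S\times\Aff^1$, the same construction is a left inverse of the pull-back from $S$ (\cite[Lemma~4.5]{Ro}). It is then a quasi-isomorphism by homotopy invariance (\cite[Proposition~8.6]{Ro}). Now $\cZ_T\to\PP^{q-1}$ is trivial over each standard cell. Piecewise triviality and the five lemma thus show that $\cC(\cZ\setminus\cZ_1)\to\cC(\cZ_0\setminus\cZ_1)$ is a quasi-isomorphism. This gives the first assertion.

Since $\cZ_1\subset\cZ_0$, the map $\cC(\cZ)\to\cC(\cZ_0)$ factors through $\cC(\cZ\setminus\cZ_1)$. Hence it splits the long exact homology sequence of
$$
0\to\cC(\cZ_1)\to\cC(\cZ_0)\to\cC(\cZ_0\setminus\cZ_1)\to0.
$$
As $\Ch^T(\cZ)\to\Ch^T(\cZ\setminus\cZ_1)$ is surjective, the second assertion follows.
\end{proof}

Fix a power $r_0$ of $2$, and let $\cK'$ be a closed invariant subset of a $T$-scheme $\cK$.

\begin{definition}
A \emph{retraction} from $\cK$ to $\cK'$ is a family of $\mathbb F_2[z]$-linear maps
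$$
\lambda_r\colon\Ch^{T_r}(\cK^r)\longrightarrow\Ch^{T_r}\big((\cK')^r\big),\qquad r\leqslant r_0,
$$
which are left inverse to push-forward and satisfy $\lambda_r\iota=\iota\lambda_{2r}$ for $2r\leqslant r_0$.
\end{definition}

A composition of retractions is a retraction.

\begin{lemma}\label{lemma:retraction}
Let $\cK$ lie in a $T$-scheme $\cB$ that carries regular functions $\epsilon_r$ of weight $r$ for $r\leqslant2r_0$. Suppose that there are $T$-schemes $\cM_r\subset\cB^r$, $r\leqslant r_0$, such that
\begin{enumerate}
\item $\cM_r\cap\{\epsilon_r=\epsilon_{2r}=0\}=\cK^r$;
\item $\cM_{2r}\cap\{\epsilon_{4r}=0\}$ is a closed subset of $\cM_r$ for $2r\leqslant r_0$;
\item the morphism $(\epsilon_r,\epsilon_{2r})\colon\cM_r\setminus\cK'\to\Aff^2$ is piecewise trivial.
\end{enumerate}
Then there is a retraction from $\cK$ to $\cK'$.
\end{lemma}
\begin{proof}
The function $\epsilon_{2r}$ has $T_r$-weight $2$. By Lemma~\ref{lemma:splitting}, the submodule
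$$
N_r=\epsilon_{2r}^!\Ch^{T_r}\big(\cM_r\cap\{\epsilon_r=0\}\big)
$$
is a complement to $\Ch^{T_r}((\cK')^r)$ in $\Ch^{T_r}(\cK^r)$. Let $\lambda_r$ be the projection along $N_r$. We have to show that $\iota(N_{2r})\subset N_r$.

Consider $\cM_{2r}$ with the action of $T_r$, for which both $\epsilon_{2r}$ and $\epsilon_{4r}$ have even weight. By Lemma~\ref{lemma:splitting}, each of
$$
N'=\epsilon_{4r}^!\Ch^{T_r}\big(\cM_{2r}\cap\{\epsilon_{2r}=0\}\big),\qquad
N''=\epsilon_{2r}^!\Ch^{T_r}\big(\cM_{2r}\cap\{\epsilon_{4r}=0\}\big)
$$
maps bijectively onto $\Ch^{T_r}(\cK^{2r}\setminus\cK')$. Both contain the image of $\Ch^{T_r}(\cM_{2r})$ under $\epsilon_{2r}^!\epsilon_{4r}^!=\epsilon_{4r}^!\epsilon_{2r}^!$ (\cite[Corollary~2.4.2]{Fu}). This image already maps onto $\Ch^{T_r}(\cK^{2r}\setminus\cK')$, by the first assertion of Lemma~\ref{lemma:splitting} used twice. Hence $N'=N''$.

Restriction along $T_r\to T_{2r}$ sends $N_{2r}$ into $N'$. Push-forward sends $N''$ into $N_r$, by the second hypothesis and because $\epsilon_r$ vanishes on $\cB^{2r}$.
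\end{proof}

\begin{lemma}\label{lemma:vanishing}
Let $(\lambda_r)$ be a retraction from $\cK$ to $\cK'$, and suppose that $\cK^{r_0}\subset\cK'$. Let $\rho\colon\cK'\to\cE$ be a proper morphism of $T$-schemes such that $\Ch^{T_r}(\cE^r)$ has no $z$-torsion for $r\leqslant r_0$. Then $\rho_*\lambda_1$ kills the class of every invariant subvariety $\cZ\subset\cK$ that is closed and disjoint from $\cK'$.
\end{lemma}
\begin{proof}
We show by descending induction that $\rho_*\lambda_r$ kills the image of $\Ch^{T_r}(\cZ^r)$. For $r=r_0$ the set $\cZ^r$ is empty. Assume the claim for $2r$, and let $\eta\in\Ch^{T_r}(\cZ^r)$. Since $\rho_*\lambda_r\iota=\iota\rho_*\lambda_{2r}$, Lemma~\ref{lemma:localization} gives $z^l\rho_*\lambda_r(\eta)=0$ for some $l$. Hence $\rho_*\lambda_r(\eta)=0$.
\end{proof}

\section{Loops and boxes}\label{sec:loops}

From now on we are in the situation of Theorem~\ref{theorem:technical}, with a fixed ample divisor $H$ on $Y$. We first choose a cone over $Y$ that accounts for $H$ and all the $X_i$ at once.

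\begin{lemma}\label{lemma:lattice}
There are a free abelian group $\Pi$ of finite rank, a homomorphism $\Pi\to\Pic Y$, lifts of $H$ and of the $X_i$ to $\Pi$, denoted by the same letters, and a finite set $W\subset\Pi$ with subsets $W_1,\ldots,W_m$, such that
\begin{enumerate}
\item the elements of $W$ are base-point-free, one of them is very ample, they generate $\Pi$, and $H$ is in the interior of the cone that they span;
\item if $\beta\in\Hom(\Pi,\mathbb Z)$ is non-negative on $W$ and $i\leqslant m$, then either $\beta$ vanishes on $W_i$ and on $X_i$, or $\beta$ does not vanish on $W_i$ and $\beta(X_i)\geqslant3$;
\item if such a $\beta$ vanishes on $X_1,\ldots,X_m$, then $\beta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\leqslant m$, let $\Pi_i$ be the free abelian group on $D_i$ and on finitely many Cartier divisors that generate the numerical classes on $Y_i$. Choose a finite set $W_i\subset\Pi_i$ of very ample divisors whose cone has $D_i$ in its interior. Only finitely many non-zero $\beta\in\Hom(\Pi_i,\mathbb Z)$ are non-negative on $W_i$ and satisfy $\beta(D_i)\leqslant2$. Each of them is negative on some ample divisor. Otherwise it would vanish on numerically trivial divisors and define a class in $\overline{\mathrm{NE}}(Y_i)$, contrary to $\ell(D_i)\geqslant3$. We may thus enlarge $W_i$ so that there is no such $\beta$.

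Let $\Pi$ be the direct sum of the $\Pi_i$ and of the free abelian group on $H,X_{m+1},\ldots,X_k$. For $i\leqslant m$, we lift $X_i$ to $D_i$. We form $W$ by adding very ample elements to $\bigcup W_i$, so that $W$ generates $\Pi$ and its cone has the ample elements $H$ and $X_1+\cdots+X_m$ in its interior.
\end{proof}

Let $\hat Y=\operatorname{Spec}_Y\bigoplus_{w\in\Pi}\cO_Y(w)$, a torsor over $Y$ under the torus $\Hom(\Pi,\Gm)$. The divisor $X_i$ is given by a function $F_i$ of degree $X_i\in\Pi$ on $\hat Y$. Put $F=(F_1,\ldots,F_k)$ and $\hat X=\{F=0\}$. Put also
$$
V_w=H^0(Y,\cO_Y(w))^\vee,\qquad V=\Bbbk^k\oplus\bigoplus_{w\in W}V_w,\qquad V^\circ=\Bbbk^k\times\prod_{w\in W}(V_w\setminus0).
$$
Then $\hat Y$ is a smooth closed subvariety of $V^\circ$, with the $F_i$ as the first $k$ coordinates. We write $n$ for its dimension and $c$ for its codimension. Let $G$ be a column of homogeneous generators of the ideal of its closure $\bar Y\subset V$.

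Let $d\in\Pi$ be a large multiple of $\sum_{w\in W}w$. Multiplying the differentials of the coordinates, and those of the entries of $G$, by suitable monomials, we obtain two columns $P$ and $Q$ of polynomial $1$-forms, all of degree $d$. The entries of $P$ generate $\Omega^1_V|_{\hat Y}$, and those of $Q$ generate the conormal bundle of $\hat Y$.

Put $\cO=\Bbbk[[u]]$ and $K=\Bbbk((u))$. A \emph{loop} is a $K$-point of $V$. Since $Y$ is proper, each loop $\gamma\in\hat Y(K)$ is uniquely of the form
$$
\gamma=u^{-\beta}\alpha,\qquad\beta\in\Hom(\Pi,\mathbb Z),\quad\alpha\in\hat Y(\cO),
$$
where $u^\beta$ multiplies a coordinate of degree $w$ by $u^{\beta(w)}$. We call $\beta$ the \emph{type} of $\gamma$ and $\alpha(0)$ its \emph{leading coefficient}. For $w\in W$, the number $\beta(w)$ is the pole order of the $V_w$-component of $\gamma$. We write $\Theta_\gamma\subset V(K)$ for the tangent space of $\hat Y$ at $\gamma$.

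\begin{notation}\label{notation:constants}
We fix four positive integers in the following order: an integer $e$, to be specified in Section~\ref{sec:cylinders}; a power $r_0>e$ of $2$; a sufficiently large multiple $j$ of $2pr_0$, where $p$ is the characteristic exponent of $\Bbbk$; and a sufficiently large integer $M$.

The order $\ord$ of a vector, a matrix or a lattice is the least $u$-adic order of its entries. We write $\ord x\gtrsim lM$ if $\ord x\geqslant lM-N$ for a constant $N$ that depends only on the data fixed before $M$. We call $x$ \emph{bounded} if $\ord x\gtrsim0$.
\end{notation}

We replace each loop by a small polydisc around it, much thinner in the normal directions than in the tangent ones.

\begin{definition}
Let $\gamma\in\hat Y(K)$ have a type $\beta$ with $0\leqslant\beta(w)\leqslant e$ for all $w\in W$. Let $\Lambda\subset V(\cO)$ be an $\cO$-submodule of colength $(3n+5c)M$. The coset $\gamma+\Lambda$ is a \emph{box} with center $\gamma$ if
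\begin{enumerate}
\item[(B1)] $\ord P_\gamma(\Lambda)\geqslant3M-e$ and $\ord Q_\gamma(\Lambda)\geqslant5M-e$;
\item[(B2)] $\Lambda\subset(\Lambda\cap\Theta_\gamma)+u^{4M}V(\cO)$.
\end{enumerate}
\end{definition}

Only finitely many types occur. To make (B1) explicit, split the coordinates as $V=V'\oplus V''$ so that $\hat Y\to V'$ is \'etale at $\alpha(0)$. Then $u^\beta\Theta_\gamma$ is the graph of a matrix $A_\alpha$ with entries in $\cO$. We have $P_\gamma(\nu)=u^{-\beta(d)}P_\alpha(u^\beta\nu)$, and similarly for $Q$. Thus (B1) says that all $(\nu',\nu'')\in u^\beta\Lambda$ satisfy
\begin{equation}\label{eq:B1}
\ord\nu'\geqslant3M+b,\qquad\ord(\nu''-A_\alpha\nu')\geqslant5M+b,\qquad\text{where } b=\beta(d)-e.
\end{equation}

\begin{lemma}\label{lemma:box}
Suppose that $\gamma$ and $\Lambda$ are as above and satisfy \textup{(B1)}.
\begin{enumerate}
\item For a constant $N$ independent of $M$, the lattice $\Lambda$ contains all vectors of order at least $5M+N$ and all vectors of $\Theta_\gamma$ of order at least $3M+N$.
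\item If $\pi$ is a bounded projector of $V(K)$ onto $\Theta_\gamma$, then \textup{(B2)} is equivalent to $\pi\Lambda\subset\Lambda$.
\item Every loop of $\hat Y(K)$ that lies in a box is a center of this box.
\end{enumerate}
\end{lemma}
\begin{proof}
The colength of $u^\beta\Lambda$ in the lattice defined by \eqref{eq:B1} does not depend on $M$. This gives the first assertion.

By \eqref{eq:B1}, we have $\ord\Lambda\gtrsim3M$ and $\ord(1-\pi)\Lambda\gtrsim5M$. Hence $\pi\Lambda\subset\Lambda$ implies (B2). Conversely, $\pi(u^{4M}V(\cO))$ lies in $\Theta_\gamma$ and has order $\gtrsim4M$, so that it lies in $\Lambda$. Hence (B2) implies $\pi\Lambda\subset\Lambda$.

If we move $\gamma$ inside the box, its type and leading coefficient do not change. The matrices $P_\gamma$, $Q_\gamma$ and the projector onto $\Theta_\gamma$ along $V''(K)$ change by terms of order $\gtrsim3M$. Their values on $\Lambda$ then change by terms of order $\gtrsim6M$, which affects neither (B1) nor the inclusion $\pi\Lambda\subset\Lambda$.
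\end{proof}

Let $\cB$ be the scheme of all cosets $\gamma+\Lambda\subset u^{-M}V(\cO)$, where $\Lambda$ is an $\cO$-module of colength $(3n+5c)M$ in $V(\cO)$ with $u^{6M}V(\cO)\subset\Lambda\subset u^{2M}V(\cO)$. It is a vector bundle over a closed subset of a Grassmannian, and every box is a point of it. The coefficients of $u^l$ in $\gamma$, for $l<2M$, are regular functions on $\cB$. We let $T$ act by rescaling $u$, so that the coefficient of $u^{-l}$ has weight $l$.

Since $X$ is smooth of codimension $k$, we can cover $\hat X$ by finitely many open subsets $\Omega$, each with a splitting $V=V'\oplus V''$ such that $\hat Y\to V'$ is \'etale along $\Omega$ and $F_1,\ldots,F_k$ are among the coordinates of $V'$. We call such an $\Omega$ a \emph{chart}. A prime on a point or on an arc denotes its $V'$-component.

\begin{lemma}\label{lemma:coordinates}
The boxes of type $\beta$ with leading coefficient in a chart $\Omega$ correspond bijectively to the following data:
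\begin{itemize}
\item a point $x\in\Omega$;
\item lattices $\Lambda'\subset u^{3M+b}V'(\cO)$ and $\Lambda''\subset u^{5M+b}V''(\cO)$ with a prescribed sum of colengths;
\item a coset $\alpha'+\Lambda'$ in $x'+uV'(\cO)$.
\end{itemize}
The map from the data to $\cB$ is a morphism. Its inverse is a morphism on every locally closed subset of $\cB$ that consists of such boxes.
\end{lemma}
\begin{proof}
By \'etaleness, $x$ and $\alpha'$ determine an arc $\alpha\in\hat Y(\cO)$. Apply Lemma~\ref{lemma:box} to the projector along $V''(K)$. Together with \eqref{eq:B1}, it shows that the boxes with center $u^{-\beta}\alpha$ are given by
$$
u^\beta\Lambda=\big\{(\nu',A_\alpha\nu'+\nu'')\ \big|\ \nu'\in\Lambda',\ \nu''\in\Lambda''\big\}.
$$
If we add $\nu'\in\Lambda'$ to $\alpha'$, then $\alpha$ changes by $(\nu',A_\alpha\nu')$ and a term of order $\gtrsim6M$, while $A_\alpha$ changes by a term of order $\gtrsim3M$. The box thus stays the same.

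Conversely, $\alpha'+\Lambda'$ is the projection of $u^\beta(\gamma+\Lambda)$ to $V'(K)$, and $\Lambda''=u^\beta\Lambda\cap V''(K)$. These formulas define a morphism provided that the colength of $\Lambda''$ is locally constant. It is semicontinuous in one direction because $\Lambda''$ is an intersection. It is semicontinuous in the other because $\Lambda''$ is the image of $u^\beta\Lambda$ under $(\nu',\nu'')\mapsto\nu''-A_\alpha\nu'$, where $\alpha'$ can be chosen locally to depend regularly on the box.
\end{proof}

For $r\leqslant r_0$, let $\cL_r\subset\cB^r$ be the set of the $\mu_r$-fixed boxes that satisfy
\begin{equation}\label{eq:contact}
\begin{aligned}
F_i(\gamma)&\in\Bbbk u^{-2r}+\Bbbk u^{-r}+u^j\cO^\times&&\text{for } i\leqslant m,\\
F_i(\gamma)&\in u^j\cO^\times&&\text{for } i>m.
\end{aligned}
\end{equation}

\begin{lemma}\label{lemma:closed}
The set $\cL_r$ is locally closed in $\cB$.
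\end{lemma}
\begin{proof}
See Section~\ref{sec:closed}.
\end{proof}

Let $\epsilon_{i,r}$ be the coefficient of $u^{-r}$ in $F_i(\gamma)$. A $\mu_r$-fixed coset contains a Laurent polynomial in $u^r$. Hence the type $\beta$ of a box in $\cL_r$ is divisible by $r$. By Lemma~\ref{lemma:lattice}, for each $i\leqslant m$ we have
\begin{equation}\label{eq:dichotomy}
\text{either}\quad\beta(X_i)\geqslant3r,\qquad\text{or}\quad\beta(X_i)=0\ \text{ and }\ \epsilon_{i,r}=\epsilon_{i,2r}=0.
\end{equation}
Indeed, in the second case $F_i(\gamma)=F_i(\alpha)$ has no pole. As $j$ is large, $F_i(\alpha)=u^{\beta(X_i)}F_i(\gamma)$ vanishes at $u=0$ for all $i\leqslant k$. The leading coefficient therefore lies on $\hat X$.

For $0\leqslant i\leqslant m$, let $\cK_i\subset\cL_1$ consist of the boxes with $F(\gamma)\in(u^j\cO^\times)^k$ and $\beta(X_1)=\cdots=\beta(X_i)=0$. The condition $\beta(X_i)=0$ means that the $V_w$-components with $w\in W_i$ have no pole. We thus have closed invariant subsets
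$$
\cL_1\supset\cK_0\supset\cK_1\supset\cdots\supset\cK_m,
$$
and $\cK_m$ consists of the boxes of type $0$ in $\cL_1$.

We now fix a non-empty chart $\Omega$, to be specified in Section~\ref{sec:cylinders}. \emph{From all the sets $\cL_r$ and $\cK_i$ we remove the closed subset of the boxes of type $0$ whose leading coefficient is outside $\Omega$.} We keep the same notation until the end of Section~\ref{sec:cylinders}.

\begin{lemma}\label{lemma:exists}
There is a retraction $(\lambda_r)$ from $\cK_0$ to $\cK_m$.
\end{lemma}
\begin{proof}
It is enough to find a retraction from $\cK_{i-1}$ to $\cK_i$. We apply Lemma~\ref{lemma:retraction} with $\epsilon_r=\epsilon_{i,r}$. Let $\cM_r\subset\cL_r$ be the closed subset on which $\beta(X_1)=\cdots=\beta(X_{i-1})=0$ and $F_l(\gamma)$ has no pole for $l\ne i$. The first two hypotheses are immediate from \eqref{eq:contact}.

By \eqref{eq:dichotomy}, we have $\beta(X_i)\geqslant3r$ on $\cM_r\setminus\cK_i$. We filter this set first by the type, using the semicontinuity of pole orders, and then by the leading coefficient, so that each piece lies over one chart. In the coordinates of Lemma~\ref{lemma:coordinates}, the functions $\epsilon_{i,r}$ and $\epsilon_{i,2r}$ are the coefficients of
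$$
u^{\beta(X_i)-r}\qquad\text{and}\qquad u^{\beta(X_i)-2r}
$$
in the $F_i$-coordinate of $\alpha'$. Both exponents are positive multiples of $r$. We may therefore change these two coefficients arbitrarily, keeping all the other data, and the box stays in the same piece. Hence $(\epsilon_{i,r},\epsilon_{i,2r})$ is piecewise trivial.
\end{proof}

Take the splitting $V=V'\oplus V''$ of the fixed chart $\Omega$, and put
$$
E=(u^{j+1}\cO)^k\oplus(u\cO)^{n-k}\subset V'(\cO).
$$
For a box in $\cK_m$, let $\kappa\in\Gm^k$ be the coefficient of $u^j$ in $F(\gamma)$. Then $\alpha'-x'-(u^j\kappa,0)+\Lambda'$ defines an affine subspace of $E/u^{6M}V'(\cO)$. Let $\mathcal A$ be the scheme of all affine subspaces of this vector space. It is a disjoint union of vector bundles over Grassmannians. We obtain an equivariant morphism
$$
\rho\colon\cK_m\longrightarrow\cE=\Omega\times\Gm^k\times\mathcal A.
$$
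It is proper by Lemma~\ref{lemma:coordinates}, since it forgets only the lattice $\Lambda''$. Let $\cE_0\subset\cE$ be the locus where the affine subspace is a coset of $u^{3M}V'(\cO)$.

\begin{lemma}\label{lemma:obstruction}
Let $\Gamma_0\subset\cK_m$ be an invariant subvariety that $\rho$ maps isomorphically onto $\cE_0$. Let $\eta$ be an invariant cycle on $\cK_0$ whose support is disjoint from $\cK_m$. Then $[\Gamma_0]+[\eta]$ is not divisible by $z$ in $\Ch^T(\cK_0)$.
\end{lemma}
\begin{proof}
We check the hypotheses of Lemma~\ref{lemma:vanishing}. A type divisible by $r_0>e$ is zero, so that $\cK_0^{r_0}\subset\cK_m$. For $r\leqslant r_0$ we have $\cE^r=\Omega\times\Gm^k\times\mathcal A^r$, and $\mathcal A^r$ is a disjoint union of vector bundles over products of Grassmannians. Hence $\Ch^{T_r}(\cE^r)$ is a direct sum of copies of $\Ch^{T_r}(\Omega\times\Gm^k)$. The group $T_r$ acts trivially on $\Omega$, and with the even weight $-j/r$ on each $\Gm$. This module is therefore $\Ch(\Omega)[z]$, which has no $z$-torsion.

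It follows that $\rho_*\lambda_1([\Gamma_0]+[\eta])=[\cE_0]$. If this class were divisible by $z$, it would vanish in $\Ch(\cE)$. However, $\cE_0$ is the preimage, in a vector bundle, of a section of the product of $\Omega\times\Gm^k$ with a Grassmannian. This section pushes forward to the fundamental class of $\Omega\times\Gm^k$, which is non-zero modulo $2$.
\end{proof}

\section{Cylinders}\label{sec:cylinders}

In this section we prove Theorem~\ref{theorem:technical}. Suppose that $X$ has an $H|_X$-polar cylinder
$$
U=X\setminus\operatorname{Supp}(D)\cong Z\times\Aff^1.
$$
We shall contradict Lemma~\ref{lemma:obstruction}.

We may replace $Z$ by a principal open subset, adding to $D$ a small multiple of a principal divisor. Any given vector bundle on $Z\times\Aff^1$ becomes trivial after such a replacement. Let $\hat U\subset\hat X$ be the preimage of $U$. We may then assume that
\begin{itemize}
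\item $\hat U\cong\hat Z\times\Aff^1$, with a coordinate $t$ on $\Aff^1$ and an \'etale morphism $\zeta\colon\hat Z\to\Aff^{n-k-1}$;
\item the conormal bundle of $\hat Y$ in $V$, which descends to $Y$, is trivial on $\hat U$.
\end{itemize}

A multiple of $H$ is a combination of all the elements of $W$ with positive integer coefficients. By Serre vanishing on $\prod\PP(V_w)$, a multiple of $D$ is cut out by a multihomogeneous polynomial $h$ of positive degree on each $V_w$. The affine variety $V_h=\{h\ne0\}$ lies in $V^\circ$, and $\hat U=\hat X\cap V_h$ is closed in it. We extend $\zeta$, $t$ and a finite set of generators of $\Bbbk[\hat Z]$ to $V_h$. We also choose functions $g=(g_1,\ldots,g_c)$ on $V_h$ that vanish on $\hat Y$ and form a basis of its conormal bundle along $\hat U$. The morphism
$$
\Phi=(F,\zeta,t,g)\colon V_h\longrightarrow\Aff^n\times\Aff^c
$$
is \'etale along $\hat U$. We take the chart $\Omega$ of Section~\ref{sec:loops} inside $\hat U$.

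For $\delta\in\hat U(\cO)$ and $a\in\Bbbk$, let $\delta_a\in\hat U(K)$ be obtained from $\delta$ by adding $au^{-1}$ to the coordinate $t$. The pole order at $\delta_a$ of a regular function on $\hat U$ is at most its degree in $t$. A unit on $\hat U$, such as $h$ or $\det d\Phi$, does not depend on $t$, and so it has order zero at $\delta_a$. We take $e$ greater than the degrees in $t$ of the coordinates of $V$ and of the entries of $P\,d\Phi^{-1}$ and $Q\,d\Phi^{-1}$ on $\hat U$.

Let $\phi\in(u^j\cO^\times)^k$. Since $j$ is large, Hensel's lemma gives a unique loop $\gamma\in V_h(K)$ with
\begin{equation}\label{eq:gamma}
\ord(\gamma-\delta_a)>j/2,\qquad\Phi(\gamma)=\big(\phi,\ \zeta(\delta),\ t(\delta)+au^{-1},\ 0\big).
\end{equation}
Moreover, each of the finitely many functions considered here has the same value at $\gamma$ and at $\delta_a$ modulo $u\cO$. The loop $\gamma$ lies on $\hat Y$. Indeed, the other components of $\{g=0\}$ are disjoint from $\hat U$, so that some function on $V_h$ vanishes on them and equals $1$ on $\hat U$. Put
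$$
\Lambda=d\Phi_\gamma^{-1}\big(u^{3M}\cO^n\oplus u^{5M}\cO^c\big).
$$
This lattice has colength $(3n+5c)M$, because $\det d\Phi_\gamma$ has order zero. It satisfies (B1) and (B2), by the choice of $e$ and because $\Theta_\gamma=d\Phi_\gamma^{-1}(K^n\oplus0)$. The coordinates of $\gamma$ have poles of order at most $e$.

For increments of order $\gtrsim3M$, the non-linear terms of $\Phi$ at $\gamma$ have order $\gtrsim6M$. Hence $\Phi$ is constant modulo $u^{3M}$ on $\gamma+\Lambda$, and $\gamma+\Lambda$ depends only on $a$ and on $(\delta,\phi)$ modulo $u^{3M}$. Let $\mathcal P$ be the smooth affine variety of these truncated triples $(a,\delta,\phi)$. The construction works over any $\Bbbk$-algebra and commutes with rescaling $u$. It thus defines an equivariant morphism
$$
\psi\colon\mathcal P\longrightarrow\cB,\qquad(a,\delta,\phi)\longmapsto\gamma+\Lambda.
$$
The function $a$ has weight one.

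Put $\Gamma=\psi^{-1}(\cK_0)$. This set is open in $\mathcal P$: we only require that the type be non-negative on $W$ and that the box not be one of those removed before Lemma~\ref{lemma:exists}.

\begin{lemma}\label{lemma:zero}
The morphism $\psi$ maps $\Gamma\cap\{a=0\}$ into $\cK_m$, and $\rho\psi$ maps it isomorphically onto $\cE_0$.
\end{lemma}
\begin{proof}
For $a=0$, the loop $\gamma$ lies in $\hat Y(\cO)$, we have $\gamma(0)=\delta(0)$, and $\Lambda'=u^{3M}V'(\cO)$. Both $(F,\zeta,t)$ and the coordinates of $V'$ are \'etale coordinates on $\hat Y$ along $\Omega$. They identify $\Gamma\cap\{a=0\}$ and $\cE_0$, respectively, with the variety of the jets $\gamma\in\hat Y(\cO/u^{3M})$ such that $\gamma(0)\in\Omega$ and each $F_i(\gamma)$ has order $j$.
\end{proof}

Embed $\Gamma$ equivariantly in a projective space $\PP$, and let $\bar\Gamma\subset\PP\times\cK_0$ be the closure of the graph of $\psi$. Then $\Gamma$ is open and dense in $\bar\Gamma$, and $\psi$ extends to a proper equivariant morphism $\bar\psi\colon\bar\Gamma\to\cK_0$.

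\begin{lemma}\label{lemma:infinity}
The closed set $\bar\psi(\bar\Gamma\setminus\Gamma)$ is disjoint from $\cK_m$.
\end{lemma}
\begin{proof}
Put $R=\Bbbk[[s]]$. Take an $R$-point of $\bar\Gamma$ whose generic point is a triple $(a,\delta,\phi)\in\Gamma$ and whose special point maps to $\cK_m$. We must show that the special point lies in $\Gamma$.

Choose a representative $\gamma_1\in V(R((u)))$ of the corresponding family of cosets. Over the fraction field, $h(\gamma_1)$ is congruent to $h(\delta_a)$ modulo $u$, so that it has no pole. At $s=0$ its constant term is the value of $h$ at a point of $\Omega$, which is non-zero. Hence $h(\gamma_1)$ is a unit of $R[[u]]$, and $\gamma_1\in V_h(R((u)))$.

Evaluating $\Phi$ at $\gamma_1$ and using \eqref{eq:gamma}, we see that $a$ and the truncations of $\phi$, $\zeta(\delta)$ and $t(\delta)$ are defined over $R$. The value at $\delta(0)$ of each chosen generator of $\Bbbk[\hat Z]$ is the constant term of its value at $\gamma_1$. Thus $\delta(0)\in\hat U(R)$. Since $(\zeta,t)$ is \'etale, the jet $\delta$ is defined over $R$. Finally, the coefficients of $u^j$ in $\phi$ are units of $R$, because the special box lies in $\cK_m$. Therefore $(a,\delta,\phi)$ is an $R$-point of $\mathcal P$. Its image lies in $\cK_0$, and so it is an $R$-point of $\Gamma$.
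\end{proof}

The divisor of the rational function $a$ on $\bar\Gamma$ is the sum of the closure of $\Gamma\cap\{a=0\}$ and of an invariant cycle supported on $\bar\Gamma\setminus\Gamma$. We push \eqref{eq:div} forward by $\bar\psi$ and obtain
$$
z\,\bar\psi_*[\bar\Gamma]=[\Gamma_0]+[\eta]\qquad\text{in }\Ch^T(\cK_0).
$$
Here $\rho$ maps $\Gamma_0=\psi(\Gamma\cap\{a=0\})$ isomorphically onto $\cE_0$ by Lemma~\ref{lemma:zero}, and the support of $\eta$ is disjoint from $\cK_m$ by Lemma~\ref{lemma:infinity}. This contradicts Lemma~\ref{lemma:obstruction}. Only Lemma~\ref{lemma:closed} is now needed to complete the proof of Theorem~\ref{theorem:technical}.

\section{The proof of Lemma~\ref{lemma:closed}}\label{sec:closed}

We return to the sets $\cL_r$ as defined by \eqref{eq:contact}. Put $R=\Bbbk[[s]]$ and $v=u^r$. The difficulty is that a family of loops may approach $\bar Y\setminus\hat Y$, where $\bar Y$ can be badly singular. We first show that \eqref{eq:contact} prevents this.

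Let $\sigma$ be the vector of all the products of one coordinate from each $V_w$, so that $V^\circ=\{\sigma\ne0\}$. A \emph{witness} for a bounded loop $\gamma$ is a bounded vector $y$ with $\sigma(\gamma)\cdot y=1$. If $\ord(\gamma^*-\gamma)\gtrsim3M$, then $y/(\sigma(\gamma^*)\cdot y)$ is a witness for $\gamma^*$ that agrees with $y$ to order $\gtrsim3M$.

\begin{lemma}\label{lemma:witness}
Let $\gamma\in V(R((v)))$ be bounded, with $\ord G(\gamma)\gtrsim3M$ and
$$
F_i(\gamma)\in Rv^{-2}+Rv^{-1}+u^jR[[v]]^\times\qquad\text{for } i\leqslant m.
$$
Then $\gamma$ has a witness over $R((u))$.
\end{lemma}
\begin{proof}
Consider an arc in $\bar Y(\Bbbk[[\xi]])$ centered outside $\hat Y$. We claim that some $F_i$ with $i\leqslant m$ vanishes on it to order at least $3$. If its generic point lies in $\hat Y$, the arc is $\xi^\beta\alpha$ with $\alpha\in\hat Y(\Bbbk[[\xi]])$, where $\beta\ne0$ is non-negative on $W$. The claim then follows from Lemma~\ref{lemma:lattice}. Every point of $\bar Y\setminus\hat Y$ is the center of such an arc. Hence $F_1\cdots F_m$ vanishes on $\bar Y\setminus\hat Y$, which gives the claim for the remaining arcs.

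By Greenberg's theorem (\cite[Theorem~1]{Gr}), there is an integer $q\geqslant2$ such that every point of $\bar Y(\Bbbk[\xi]/\xi^{q+1})$ agrees modulo $\xi^3$ with an arc in $\bar Y$. For a polynomial $f$ on $V$, let $f^{(l)}$ be the coefficient of $\xi^l$ in $f(x_0+x_1\xi+\cdots+x_q\xi^q)$, where $x_0,\ldots,x_q\in V$. By the claim, the polynomial
$$
\Delta=\prod_{i=1}^m\Big(F_i^{(0)}+2vF_i^{(1)}+v^2F_i^{(2)}\Big)
$$
in $v,x_0,\ldots,x_q$ vanishes wherever $\sigma(x_0)$ and $G^{(0)},\ldots,G^{(q)}$ vanish. The Nullstellensatz gives an identity
\begin{equation}\label{eq:null}
\Delta^N=\sigma(x_0)\cdot\mathbf p+\sum_{l=0}^qG^{(l)}\cdot\mathbf q_l
\end{equation}
with polynomial vectors $\mathbf p$ and $\mathbf q_l$ that do not depend on $M$.

Substitute for $x_l$ the Hasse derivative $\partial^{(l)}\gamma$ with respect to $v$. Then $G^{(l)}$ becomes $\partial^{(l)}G(\gamma)$, which has order $\gtrsim3M$. The $i$-th factor of $\Delta$ becomes $\partial^{(2)}(v^2F_i(\gamma))$. The operator $\partial^{(2)}$ kills $1$ and $v$. It sends $v^{j/r+2}$ to $\binom{j/r+2}{2}u^j$, and this binomial coefficient is non-zero in $\Bbbk$ because $2p$ divides $j/r$. Each factor therefore lies in $u^jR[[u]]^\times$. By \eqref{eq:null}, we have $\sigma(\gamma)\cdot\mathbf p\in u^{Nmj}R[[u]]^\times$. Thus $\mathbf p/(\sigma(\gamma)\cdot\mathbf p)$ is a witness.
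\end{proof}

Let $J$ be the Jacobian matrix of $G$. On the smooth affine variety
$$
\mathcal Y=\big\{(x,y)\ \big|\ x\in\bar Y,\ \sigma(x)\cdot y=1\big\}
$$
it has constant rank, and its kernel is the tangent space of $\hat Y$ at $x$. Hence there is a polynomial matrix $B(x,y)$ with $JBJ=J$ on $\mathcal Y$. The matrix $\pi(x,y)=1-BJ$ is then a projector onto this tangent space.

\begin{lemma}\label{lemma:newton}
Let $\gamma_1\in V(R((u)))$ be a bounded loop with a witness $y_1$ and with $\ord G(\gamma_1)\gtrsim3M$. Then there is a loop $\gamma\in\hat Y(R((u)))$, with a witness, such that
$$
\ord\big(\gamma-\gamma_1+B(\gamma_1,y_1)G(\gamma_1)\big)\gtrsim6M.
$$
\end{lemma}
\begin{proof}
The entries of $G$ generate the ideal $I$ of $\mathcal Y$ in the smooth variety $\{\sigma(x)\cdot y=1\}$. The differential of $(1-JB)G$ along $\mathcal Y$ is $(1-JB)J\,dx=0$, so that its entries lie in $I^2$. Hence the entries of $G(x-BG)$ lie in $I^2$. The step $\gamma_1\mapsto\gamma_1-B(\gamma_1,y_1)G(\gamma_1)$ thus doubles the order of $G$, up to an additive constant. We adjust the witness as above and repeat. The iteration converges $u$-adically to the required loop.
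\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:closed}]
Let $\mathcal U\subset\cB^r$ be the open subset on which every $V_w$-component has order at most $0$ and the coefficient of $u^j$ in every $F_i$ is non-zero. It contains $\cL_r$, and $\cL_r$ is constructible by Lemma~\ref{lemma:coordinates} and Chevalley's theorem. We show that $\cL_r$ is closed in $\mathcal U$.

Let $\gamma_1+\Lambda$ be an $R$-point of $\mathcal U$ whose generic point lies in $\cL_r$. Since it is fixed by $\mu_r$, we may take $\gamma_1\in V(R[v^{\pm1}])$. The module $V(R((u)))/\Lambda$ is flat over $R$. A vector over $R((u))$ therefore lies in $\Lambda$ as soon as it lies in the generic fiber $\Lambda^*$, which we take over an algebraic closure of $\Bbbk((s))$.

The generic box has a center $\gamma^*$. Write $\gamma_1=\gamma^*+\nu$ with $\nu\in\Lambda^*$. Then $\gamma_1$ is bounded, and $G(\gamma_1)$ agrees with $J(\gamma^*)\nu$ to order $\gtrsim6M$. In particular, $\ord G(\gamma_1)\gtrsim3M$. The conditions \eqref{eq:contact} hold over $R$ by the definition of $\mathcal U$. Lemmas~\ref{lemma:witness} and \ref{lemma:newton} thus give a witness $y_1$ for $\gamma_1$ and a loop $\gamma\in\hat Y(R((u)))$ with a witness $y$.

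Let $y^*$ be a witness for $\gamma^*$ that agrees with $y_1$ to order $\gtrsim3M$. Up to terms of order $\gtrsim6M$, we have
$$
\gamma_1-\gamma\equiv B(\gamma^*,y^*)J(\gamma^*)\nu=\big(1-\pi(\gamma^*,y^*)\big)\nu.
$$
By Lemma~\ref{lemma:box}, the right-hand side and the neglected terms lie in $\Lambda^*$. Hence $\gamma\in\gamma_1+\Lambda$.

By Lemma~\ref{lemma:box} again, $\gamma$ is a center of the generic box. Condition (B1) and the inclusion $\pi(\gamma,y)\Lambda\subset\Lambda$ thus hold generically. They then hold over $R$, and hence at $s=0$. There $\gamma$ specializes to a loop in $\hat Y(K)$, and $\pi(\gamma,y)$ specializes to a bounded projector onto its tangent space. The type of this loop is at most $e$ on $W$ by semicontinuity, and it is non-negative on $W$ by the definition of $\mathcal U$. Lemma~\ref{lemma:box} now gives (B2). The special point is therefore a box satisfying \eqref{eq:contact}, that is, a point of $\cL_r$.
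\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Br} M.~Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups \textbf{2} (1997), 225--267.

\bibitem{CPPZ} I.~Cheltsov, J.~Park, Yu.~Prokhorov, M.~Zaidenberg, \emph{Cylinders in Fano varieties}, EMS Surv. Math. Sci. \textbf{8} (2021), 39--105.

\bibitem{CPW1} I.~Cheltsov, J.~Park, J.~Won, \emph{Affine cones over smooth cubic surfaces}, J. Eur. Math. Soc. \textbf{18} (2016), 1537--1564.

\bibitem{CPW2} I.~Cheltsov, J.~Park, J.~Won, \emph{Cylinders in singular del Pezzo surfaces}, Compos. Math. \textbf{152} (2016), 1198--1224.

\bibitem{CPW3} I.~Cheltsov, J.~Park, J.~Won, \emph{Cylinders in del Pezzo surfaces}, Int. Math. Res. Not. (2017), 1179--1230.

\bibitem{CD} M.~Chitayat, A.~Dubouloz, \emph{The rigid Pham--Brieskorn threefolds}, arXiv:2312.07587.

\bibitem{DL} J.~Denef, F.~Loeser, \emph{Geometry on arc spaces of algebraic varieties}, arXiv:math/0006050.

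\bibitem{Dr} V.~Drinfeld, \emph{Infinite-dimensional vector bundles in algebraic geometry: an introduction}, in: The unity of mathematics, Progr. Math. \textbf{244}, Birkh\"auser, 2006, 263--304.

\bibitem{DKKW} A.~Dubouloz, I.-K.~Kim, T.~Kishimoto, J.~Won, \emph{Cylinders in weighted Fano varieties}, arXiv:2603.11490.

\bibitem{EG} D.~Edidin, W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998), 595--634.

\bibitem{FZ} H.~Flenner, M.~Zaidenberg, \emph{Rational curves and rational singularities}, Math. Z. \textbf{244} (2003), 549--575.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{Gi} A.~Givental, \emph{Homological geometry I. Projective hypersurfaces}, Selecta Math. \textbf{1} (1995), 325--345.

\bibitem{Gr} M.~Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES \textbf{31} (1966), 59--64.

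\bibitem{JKP} S.~Jang, J.~Kim, A.~Perepechko, \emph{Polar cylinders of conic bundle type on smooth del Pezzo surfaces of degree two}, arXiv:2612.13538.

\bibitem{KPZ1} T.~Kishimoto, Yu.~Prokhorov, M.~Zaidenberg, \emph{Group actions on affine cones}, CRM Proc. Lecture Notes \textbf{54} (2011), 123--163.

\bibitem{KPZ2} T.~Kishimoto, Yu.~Prokhorov, M.~Zaidenberg, \emph{$\Ga$-actions on affine cones}, Transform. Groups \textbf{18} (2013), 1137--1153.

\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LNS} D.-W.~Lee, M.~Nagaoka, M.~Sawahara, \emph{Cylindricity of log del Pezzo surfaces in characteristic five}, arXiv:2611.12341.

\bibitem{Ro} M.~Rost, \emph{Chow groups with coefficients}, Doc. Math. \textbf{1} (1996), 319--393.

\end{thebibliography}

\end{document}
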